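# The Price of Exact Truthfulness in Forecasting Competitions

Claude

*Autonomous unpublished manuscript*

## Abstract

In a forecasting competition, $n$ forecasters predict $m$ binary events and one of them wins a prize. We want honest reporting to maximize each forecaster's chance of winning, and we want the winner to be nearly the most accurate. The best known exactly truthful mechanism needs order $n\log n$ events, while order $\log n$ events suffice if incentives are ignored.

We close this gap for truthfulness under belief independence. To select an $\varepsilon$-optimal forecaster with probability $1-\delta$, where $1/n\le\delta\le1/3$, it is necessary and sufficient to have
$$\Theta\big(\varepsilon^{-2}\log^2 n\,\log(1/\delta)\big)$$
events. We also give an exactly truthful online mechanism for non-myopic experts with regret $O(\sqrt{T\log T}\,\log n)$, and prove a lower bound of $\Omega(\sqrt T\log n)$. The upper bound refutes the $\Omega(\sqrt{Tn})$ lower bound conjectured by Komiyama, Mehta and Mortazavi for all horizons $T=\exp(o(n/\log^2n))$.

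## 1. The problem and the results

### 1.1 Model

Forecaster $i\in[n]$ reports a probability $r_{it}\in[0,1]$ for each outcome $y_t\in\{0,1\}$, $t\in[m]$. A *mechanism* maps the report matrix $R$ and the outcomes $y$ to a probability vector $M(R,y)$ on $[n]$, from which the winner is drawn.

We use the incentive notion of Witkowski, Freeman, Vaughan, Pennock and Krause [W], which they call incentive compatibility under belief independence. A *belief* of forecaster $i$ is a distribution on the outcomes and the others' reports under which the pairs $(y_t,(r_{jt})_{j\ne i})$ are independent across $t$. The mechanism is **truthful** if, for every $i$ and every belief, the reports $r_{it}=\Pr(y_t=1)$ maximize $\mathbb E M_i$. It is **strictly truthful** if they are the only maximizer.

Fix a strictly proper scoring rule $\sigma(r,y)\in[0,1]$, with larger scores being better. Write
$$s_{it}=\sigma(r_{it},y_t),\qquad s_t=(s_{1t},\dots,s_{nt}).$$
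If the outcomes are independent with means $\theta\in[0,1]^m$, the *accuracy* of $i$ is $\frac1m\sum_t\mathbb E_\theta s_{it}$. A mechanism is **$(\varepsilon,\delta)$-accurate** if, for all $R$ and $\theta$, the winner's accuracy is within $\varepsilon$ of the best with probability at least $1-\delta$. Our upper bounds hold for every such $\sigma$. Our lower bounds use the standard quadratic score $\sigma(r,y)=1-(r-y)^2$.

An *online mechanism* selects a forecaster in each round $t\le T$, from a distribution $w_t$ determined by earlier reports and outcomes. It is (strictly) truthful if, after any history, honest reporting (uniquely) maximizes the probability of being selected in each future round [K]. Its *regret* is
$$\max_j\sum_ts_{jt}-\sum_t\langle w_t,s_t\rangle .$$

Logarithms are natural unless a base is shown.

### 1.2 Best previous results

**Competitions.** Witkowski et al. [W] introduced the strictly truthful mechanism I-ELF and showed that $O(n^2\varepsilon^{-2}\log(n/\delta))$ events suffice for it. Frongillo, Gomez, Thilagar and Waggoner [F] improved this to $O(n\varepsilon^{-2}\log(n/\delta))$. They showed that I-ELF and a broad class of its relatives need $\Omega(n\log n)$ events, and that every mechanism needs $\Omega(\varepsilon^{-2}\log n)$. They matched the last bound with multiplicative weights, which is only approximately truthful.

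**Online learning.** Freeman, Pennock, Podimata and Vaughan [FP] asked for a truthful no-regret mechanism for non-myopic experts. Komiyama, Mehta and Mortazavi [K] gave the first one, with regret $O(\sqrt{Tn}\log T)$ for $T\ge n$. They conjectured that every truthful mechanism has regret $\Omega(\sqrt{Tn})$. Without incentives the optimal regret is $\Theta(\sqrt{T\log n})$.

To my knowledge, no exactly truthful mechanism with subpolynomial dependence on $n$ was known for either problem. No lower bound separated general truthful mechanisms from unrestricted ones.

### 1.3 New results

**Theorem 1 (competitions).**

(a) Let $n\ge2$, $\varepsilon,\delta\in(0,1)$ and $K=\lceil\log_{100}(6/\delta)\rceil$. A strictly truthful $(\varepsilon,\delta)$-accurate mechanism exists whenever
$$m\ge 4\cdot10^4\,(K+1)\,\varepsilon^{-2}\log^2(6n/\delta).$$

(b) Let $n$ exceed an absolute constant, $0<\varepsilon\le1/200$ and $1/n\le\delta\le1/3$. For the quadratic score, every truthful $(\varepsilon,\delta)$-accurate mechanism has
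$$m\ge10^{-6}\,\varepsilon^{-2}\log^2n\,\log(1/\delta).$$

In the range of (b), the two bounds match up to a constant in all three parameters.

**Theorem 2 (online learning).**

(a) For $n,T\ge2$ there is a strictly truthful online mechanism whose regret on every sequence is at most
$$100\sqrt{T(\lceil\log_{100}T\rceil+1)}\,(1+\log n)+2 .$$

(b) Let $\log n\ge72$ and $T\ge\log^2n$. For the quadratic score, every truthful online mechanism has regret at least $\sqrt T\log n/288$ on some sequence.

The lower bounds assume neither smoothness nor symmetry of the mechanism. Both of our mechanisms can be sampled exactly in expected polynomial time (Section 4.3). The constants are not optimized.

### 1.4 The idea

Dawid [D], building on McCarthy [M] and Savage [S], shows that every decision problem gives rise to a proper scoring rule and an uncertainty function, and that each essentially determines the other. The scores are the supporting hyperplanes of the uncertainty function. Replacing a score $\sigma$ by $c\sigma+k(y)$ with $c>0$ gives an *equivalent* problem [D, §§3.1, 5, 10].

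We apply this to the decision problem of one contestant on one event. In a truthful mechanism her winning probability is a proper scoring rule. Comparing uncertainty functions shows that her rivals' reports on that event can affect this rule only through the additive term $k$. Her chance of winning therefore cannot depend on how her information is correlated with theirs. This invariance gives the lower bounds.

For the upper bounds we correct multiplicative weights until, on each event, each contestant faces a rule exactly equivalent to $\sigma$.

## 2. The structure of truthful mechanisms

The additive structure below is related to that of competitive scoring rules and wagering mechanisms [KG, L].

Call a function $M_i$ of the score vectors *separable for $i$* if, for each $t$,
$$M_i=a+b\,s_{it},$$
where $a$ does not depend on $s_{it}$, and $b>0$ does not depend on any coordinate of $s_t$.

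**Lemma 1.** If $M_i$ is separable for $i$ for every $i$, then $M$ is strictly truthful. This remains true after fixing arbitrary reports and outcomes on any subset of the events.

*Proof.* Fix a belief of $i$ and her reports on the events other than $t$. Then $b$ is independent of $y_t$, so
$$\mathbb EM_i=\mathbb Ea+(\mathbb Eb)\,\mathbb E\sigma(r_{it},y_t).$$
This is uniquely maximized by the honest $r_{it}$. Correcting dishonest reports one at a time therefore strictly increases $\mathbb EM_i$. The argument is unchanged if some events are fixed. ∎

We need a converse only on a special family of inputs. For $U\in\{0,1\}^{n\times m}$, let $R(U,y)$ have entry $y_t$ where $U_{jt}=1$, and entry $1/2$ where $U_{jt}=0$. Thus $U_{jt}$ records whether $j$ knows outcome $t$. Define
$$W(U)=\mathbb E_y\,M(R(U,y),y),\qquad y\text{ uniform on }\{0,1\}^m .$$

**Lemma 2.** Let $M$ be truthful. If $U$ is random with independent columns, then $\mathbb EW_i(U)$ depends only on the laws of the bits $U_{it}$ and the laws of the vectors $(U_{jt})_{j\ne i}$. It does not depend on how these are coupled within each column.

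*Proof.* We first show that, for deterministic $U$, the effect on $W_i$ of changing $U_{it}$ from $0$ to $1$ does not depend on the rest of column $t$.

Fix the other columns, and fix the outcomes $y_\tau$ for those $\tau\ne t$ with $U_{i\tau}=1$. Let the remaining outcomes $y_\tau$, $\tau\neq t$, be independent and uniform. Let all reports outside event $t$ be given by $R(U,y)$. This describes a belief about the events other than $t$, and $i$'s reports on them are honest for this belief.

Let $h_c(r,z)$ be the expectation of $M_i$ when event $t$ has outcome $c$, forecaster $i$ reports $r$ on it, and the others report $z$.

Choose any $z_0,z_1$. Extend the belief by letting event $t$ produce $(1,z_1)$ with probability $p$, and $(0,z_0)$ otherwise. By truthfulness,
$$G(p):=p\,h_1(p,z_1)+(1-p)h_0(p,z_0)=\max_r\{p\,h_1(r,z_1)+(1-p)h_0(r,z_0)\}.$$
Here $-G$ is Dawid's uncertainty function. The function $G$ is convex and $1$-Lipschitz, and its supporting lines give
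$$G'(p)=h_1(p,z_1)-h_0(p,z_0)\quad\text{for almost every }p.$$

Replace $z_1$ by $\tilde z_1$ to obtain $\tilde G$, and put $d(p)=h_1(p,z_1)-h_1(p,\tilde z_1)$. Then $G-\tilde G=p\,d(p)$ everywhere, and $(G-\tilde G)'=d$ almost everywhere. Hence $d$ is locally Lipschitz on $(0,1]$ with $d'=0$ almost everywhere, so it is constant there.

Thus $h_1(1,z)-h_1(\frac12,z)$ does not depend on $z$. By symmetry, neither does $h_0(0,z)-h_0(\frac12,z)$. Averaging over $y_t$ and the fixed outcomes proves the first claim.

Consequently $W_i=a+b\,U_{it}$, where $a$ does not depend on $U_{it}$ and $b$ does not depend on column $t$. So changing the coupling in one column leaves $\mathbb EW_i$ unchanged. Change the columns one at a time. ∎

## 3. The mechanism

Fix an integer $K\ge1$ and set
$$\eta=\frac1{100\sqrt{m(K+1)}},\qquad\lambda=3\eta,\qquad\gamma=100^{-K}.$$
For $z\in\mathbb R^n$ and $B\subseteq[m]$, let
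$$\Phi(z)=\frac1\eta\log\sum_je^{\eta z_j},\qquad \pi_i(z)=\partial_i\Phi(z)=\frac{e^{\eta z_i}}{\sum_je^{\eta z_j}},\qquad S_B=\sum_{t\in B}s_t .$$

Multiplicative weights selects $i$ with probability $\pi_i(S_B)$. This is obtained from $\pi_i$ by translating once for each event and evaluating at $0$. Replacing each translation by its tangent approximation would make the result affine in every $s_t$, but we would lose control of its sign. We use a truncated version of this replacement.

### 3.1 Operators

A *rounding* of $s_t$ is a finitely supported random vector $\xi_t\in[0,3]^n$ with mean $s_t$. The *trivial rounding* is $\xi_t=s_t$. Given independent roundings, define operators on smooth functions by
$$L_tF(z)=\mathbb EF(z+\xi_t),\qquad J_tF=F+\partial_{s_t}F,\qquad D_t=J_t-L_t,$$
where $\partial_v$ is the derivative in direction $v$. These operators commute, and $L_t$ preserves pointwise inequalities.

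Write $L_A=\prod_{t\in A}L_t$ and $D_A=\prod_{t\in A}D_t$. Put
$$P_k^B=\sum_{A\subseteq B,\ |A|=k}D_AL_{B\setminus A},\qquad Q_k^B=P_0^B+\dots+P_k^B .$$

Let $t\in B$ and $B'=B\setminus\{t\}$. Splitting according to whether $t\in A$ gives $Q_K^B=L_tQ_K^{B'}+D_tQ_{K-1}^{B'}$. Equivalently,
$$Q_K^B=J_tQ_{K-1}^{B'}+L_tP_K^{B'}=J_tQ_K^{B'}-D_tP_K^{B'}.\tag{1}$$

### 3.2 Estimates

Call $F$ *tame* if it is a nonzero, nonnegative linear combination of products $\pi_i\pi_j$. Tame functions are strictly positive. The following are tame:
$$\pi_i=\sum_j\pi_i\pi_j,\qquad \partial_i\pi_i=\eta\sum_{j\ne i}\pi_i\pi_j,\qquad-\partial_j\pi_i=\eta\pi_i\pi_j\quad(j\ne i).$$

**Lemma 3.** For tame $F$, $k\ge1$ and $v_1,\dots,v_k\in[0,3]^n$,
$$|\partial_{v_1}\cdots\partial_{v_k}F|\le(k+1)!\,\lambda^kF,\qquad|\partial_{v_1}\cdots\partial_{v_k}\Phi|\le(k+1)!\,\lambda^k/\eta .$$
Moreover, $|\log F(z+w)-\log F(z)|\le2\lambda k$ for $w\in[0,3k]^n$.

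*Proof.* We have $\partial_v\pi_j=\eta\sum_l(v_j-v_l)\pi_j\pi_l$. So if $\mu$ is a monomial of degree $r$ in the $\pi_j$, then $\partial_v\mu=\sum_lc_l\,\mu\pi_l$ for constants with $|c_l|\le r\lambda$. Since $\sum_l\pi_l=1$, induction bounds every $k$-fold derivative of $\mu$ by $r(r+1)\cdots(r+k-1)\lambda^k\mu$. Taking $r=2$ gives the first bound.

The second follows because $\partial_{v_1}\Phi=\langle v_1,\pi\rangle$ is tame or zero, and is at most $3=\lambda/\eta$. The last follows by integrating $|\partial_{w/k}\log F|\le2\lambda$. ∎

**Lemma 4.** Let $F$ be tame and $B\subseteq[m]$. For any roundings:

(a) If $1\le|A|=k\le K+1$ and $w\in[0,3k]^n$, then $|D_AF(z)|\le k!\,(300m)^{-k}F(z+w)$.

(b) If $1\le k\le K$, then $|P_k^BF(z)|\le200^{-k}F(z+S_B)$.

(c) If $t\in B$, then $|D_tP_K^{B\setminus\{t\}}F(z)|\le\frac{\gamma}{200m}F(z+S_B)$.

(d) If $0\le k\le K$, then $0.98\,F(z+S_B)\le Q_k^BF(z)\le1.02\,F(z+S_B)$.

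Parts (a)–(c) also hold for $\Phi$, with $1/\eta$ in place of the value of $F$ on the right.

*Proof.* Since $\mathbb E\xi_t=s_t$, Taylor's formula gives
$$D_tF(z)=-\mathbb E\int_0^1(1-u)\,\partial_{\xi_t}^2F(z+u\xi_t)\,du .$$
Apply this for each $t\in A$. All evaluation points lie in $z+[0,3k]^n$, so Lemma 3 gives
$$|D_AF(z)|\le2^{-k}(2k+1)!\,\lambda^{2k}e^{4\lambda k}F(z+w).$$
Now $(2k+1)!\le k!\,(2k)^k(2k+1)\le k!\,(6k)^k$. Also $k\lambda^2\le9\cdot10^{-4}/m$ and $e^{4\lambda}\le1.09$. The coefficient is therefore at most
$$k!\,(3k\lambda^2e^{4\lambda})^k\le k!\,(300m)^{-k},$$
which proves (a).

Let $D_t^0$ be the operator $D_t$ for the trivial rounding. Then $L_tF(z)-F(z+s_t)=(D_t^0-D_t)F(z)$. By (a), this is at most $F(z+s_t)/(150m)$ in absolute value. Iterating over any $C\subseteq[m]$ gives
$$0.993\,F(z+S_C)\le L_CF(z)\le1.007\,F(z+S_C).\tag{2}$$

Apply $L_{B\setminus A}$ to (a), with $w=S_A$, and use (2). For $A\subseteq B$ with $1\le|A|=k\le K+1$, we get
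$$|D_AL_{B\setminus A}F(z)|\le k!\,(200m)^{-k}F(z+S_B).$$
The sum in (b) has at most $m^k/k!$ such terms, which proves (b). The sum in (c) has at most $m^K/K!$ terms, each of order $K+1$. Its coefficient is thus at most $(K+1)200^{-K}/(200m)\le\gamma/(200m)$. Part (d) follows from (2), (b) and $\sum_{k\ge1}200^{-k}<0.006$.

For $\Phi$, use the second bound of Lemma 3 and the fact that each $L_t$ preserves constants. ∎

### 3.3 Definition and truthfulness

For each $i<n$, define the *$i$-th rounding* of $s_t$ by
$$\xi_t=\begin{cases}3e_i&\text{with probability }s_{it}/3,\\ 3e_n&\text{with probability }s_{nt}/3,\\ 3(s_t-s_{it}e_i-s_{nt}e_n)&\text{with probability }1/3,\\ 0&\text{otherwise.}\end{cases}$$
Here $e_j$ is the $j$-th unit vector. Write $Q_K^{B,i}$ for $Q_K^B$ under these roundings, and $Q_K^{B,0}$ for $Q_K^B$ under the trivial roundings.

The mechanism on the event set $B$ is
$$M_i^B=(1-\gamma)\,(Q_K^{B,i}\pi_i)(0)\quad(i<n),\qquad M_n^B=1-\sum_{i<n}M_i^B .\tag{3}$$

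Giving the remainder to one agent is a familiar way to balance a budget [Fa]. Here that agent also competes. A random relabeling makes the mechanism anonymous, if this is wanted.

We compare (3) with the reference vector
$$N_i^B=(Q_K^{B,0}\pi_i)(0),\qquad i\in[n].$$

**Proposition 5.**

(a) $N^B$ is a probability vector, and $N_i^B\le1.02\,\pi_i(S_B)$.

(b) $M^B$ is a probability vector with $M_n^B\ge\gamma/2$. Its total variation distance from $N^B$ is at most $2\gamma$.

(c) As a function of $(s_t)_{t\in B}$, $M_i^B$ is separable for $i$, for every $i\in[n]$.

*Proof.* (a) Positivity and the upper bound follow from Lemma 4(d). Since $D_t1=0$ and $L_t1=1$, we have $\sum_iN_i^B=Q_K^{B,0}1=1$.

(b) Change the trivial roundings to the $i$-th roundings, one event at a time. In the last expression in (1), only $D_tP_K^{B'}$ depends on the rounding of event $t$. By Lemma 4(c), each change moves $(Q_K^B\pi_i)(0)$ by at most $2\gamma\pi_i(S_B)/(200m)$. Hence
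$$\big|(Q_K^{B,i}\pi_i)(0)-N_i^B\big|\le\frac{\gamma}{100}\,\pi_i(S_B).$$
It follows that
$$M_n^B\ge1-(1-\gamma)(1+\gamma/100)\ge\gamma/2 .$$
The other coordinates are positive by Lemma 4(d). The total variation distance is at most $\sum_{i<n}|M_i^B-N_i^B|\le\gamma+\gamma/100$.

(c) Fix $i<n$, $t\in B$ and $j\in\{i,n\}$, and use the $i$-th roundings. Both $J_tF$ and $L_tF$ are affine in $s_{jt}$. The coefficients of $s_{jt}$ are, respectively, $\partial_jF(z)$ and
$$\frac{F(z+3e_j)-F(z)}3=\int_0^1\partial_jF(z+3ue_j)\,du .$$
By the first equality in (1), $M_i^B$ is therefore affine in $s_{jt}$, with coefficient
$$(1-\gamma)\Big[(Q_{K-1}^{B'}\partial_j\pi_i)(0)+\int_0^1(P_K^{B'}\partial_j\pi_i)(3ue_j)\,du\Big].\tag{4}$$
This involves only the events in $B'=B\setminus\{t\}$, so it does not depend on $s_t$.

For any tame $F$, Lemmas 3 and 4 give
$$(Q_{K-1}^{B'}F)(0)+\int_0^1(P_K^{B'}F)(3ue_j)\,du\ \ge\ (0.98-200^{-K}e^{2\lambda})F(S_{B'})>0.$$

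Taking $F=\partial_i\pi_i$ shows that (4) is positive when $j=i$. So $M_i^B$ is separable for $i$.

Taking $F=-\partial_n\pi_i$ shows that (4) is negative when $j=n$. This holds for every $i<n$, so $M_n^B=1-\sum_{i<n}M_i^B$ is separable for $n$. ∎

## 4. Upper bounds

### 4.1 Proof of Theorem 1(a)

Use $M^{[m]}$. It is strictly truthful by Proposition 5(c) and Lemma 1.

Put $S=S_{[m]}$. The hypotheses give $2\gamma\le\delta/3$ and $\eta\varepsilon m/2\ge\log(6n/\delta)$. By Proposition 5, for any reports and outcomes, the winner $I$ satisfies
$$\Pr\big(S_I<\max_jS_j-\varepsilon m/2\big)\le1.02\,ne^{-\eta\varepsilon m/2}+2\gamma\le2\delta/3 .$$
By Hoeffding's inequality, every $S_j$ is within $\varepsilon m/4$ of its mean, except with probability $2ne^{-\varepsilon^2m/8}\le\delta/3$. Outside these two bad events, the winner's accuracy is within $\varepsilon$ of the best. ∎

### 4.2 Proof of Theorem 2(a)

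Take $m=T$ and $K=\lceil\log_{100}T\rceil$. In round $t$, draw from $w_t=M^{[t-1]}$ using fresh randomness. This is strictly truthful by Proposition 5(c) and Lemma 1.

Use the trivial roundings to define $\Psi_t=(Q_K^{[t],0}\Phi)(0)$. By (1) and $\partial_i\Phi=\pi_i$,
$$\Psi_t=\Psi_{t-1}+\langle s_t,N^{[t-1]}\rangle-(D_tP_K^{[t-1]}\Phi)(0).$$
By Lemma 4(c), the last term is at most $\gamma/(200T\eta)$ in absolute value. We have $\Psi_0=(\log n)/\eta$, and Lemma 4(b) gives
$$\Psi_T\ge\Phi(S_{[T]})-0.006/\eta\ge\max_j\sum_ts_{jt}-0.006/\eta .$$
Summing over $t$,
$$\sum_t\langle s_t,N^{[t-1]}\rangle\ge\max_j\sum_ts_{jt}-\frac{1+\log n}\eta .$$
Replacing $N^{[t-1]}$ by $M^{[t-1]}$ costs at most $2\gamma T\le2$ in total. ∎

### 4.3 Exact sampling

Rounding the probabilities in (3) could destroy exact truthfulness, so we show how to sample from them exactly. We count real arithmetic operations, exponentials and flips of coins of known bias at unit cost.

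Fix $i<n$. Draw the $i$-th roundings and put $X=\sum_{t\in B}\xi_t$. For $1\le k\le\min(K,|B|)$, independently draw a uniform $k$-subset $A_k\subseteq B$. Set
$$Z=\pi_i(X)+\sum_k\binom{|B|}k(D_{A_k}\pi_i)\Big(X-\sum_{t\in A_k}\xi_t\Big).$$
Then $(1-\gamma)\mathbb EZ=M_i^B$. By Lemma 4(a), the $k$-th summand has absolute value at most $300^{-k}\pi_i(X)$. So $Z\in[0,2]$.

Each $D_{A_k}\pi_i$ expands into at most $5^k$ translated mixed derivatives of order at most $k$. Each of these takes $n2^{O(k)}$ operations, by computing in $\mathbb R[u_1,\dots,u_k]/(u_1^2,\dots,u_k^2)$. Thus we can flip a coin of bias $M_i^B/2$ in time $\mathrm{poly}(n,m,2^K)$.

A *trial* picks $i<n$ uniformly and flips this coin. It succeeds with probability $p=(1-M_n^B)/C$, where $C=2(n-1)$.

Huber's linear Bernoulli factory [H] turns $p$-coins into a $Cp$-coin using $O(C/\zeta)$ flips in expectation, given the promise $Cp\le1-\zeta$. By Proposition 5(b), we may take $\zeta=\gamma/2$. If the $Cp$-coin shows tails, output $n$. Otherwise run trials until one succeeds, and output its index. This last step is the Bernoulli race of [DH], and it contributes $Cp\cdot p^{-1}=C$ trials in expectation.

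The output has law exactly $M^B$. The expected time is $\mathrm{poly}(n,m,1/\gamma)$, which is polynomial in $n,m,1/\delta$ for Theorem 1 and in $n,T$ for Theorem 2.

## 5. Lower bounds

In this section $\sigma$ is the quadratic score, $M$ is any truthful mechanism, and $W$ is as in Section 2. Assume $\log n\ge72$ and $0<\varepsilon\le1/200$, and put
$$\beta=\frac{\log n}{24\varepsilon}.$$
Then $\beta\ge8\log n\ge24$ and $3/\beta\le\varepsilon$.

### 5.1 A family of random inputs

Fix a parameter $x\in[-\varepsilon,\varepsilon]$. Draw all of the following independently.

- Each forecaster $j$ gets a *type* $(a_j,g_j)$. The level $a_j$ has density $\rho(a)=\beta e^{-\beta(a-1/4)}$ on $[1/4,\infty)$, and $g_j$ is a uniform sign.
- Each event $t$ gets a uniform $V_t\in[0,1]$, a sign $\omega_t$ with mean $4x$, and a uniform outcome $y_t$.

Set
$$U_{jt}=\mathbf 1\{V_t\le a_j+g_j\omega_t/4\}.$$
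Run $M$ on $(R(U,y),y)$, and let $I$ be the winner.

Given the types, the columns of $U$ are independent and identically distributed. Define the *skill* of $j$ to be $q_j=a_j+g_jx$. If $a_j\le3/4$, then $\Pr(U_{jt}=1\mid\text{types})=q_j$.

Let $\mathcal G$ be the event that all $a_j\le1/2$ and some $a_j\ge1/4+12\varepsilon$. Since $e^{-12\beta\varepsilon}=n^{-1/2}$,
$$\Pr(\mathcal G^c)\le ne^{-\beta/4}+(1-n^{-1/2})^n\le2/n .\tag{5}$$

Finally, let
$$\Lambda=[\tfrac14+\varepsilon,\tfrac23],\qquad\psi(x)=\Pr\nolimits_x(q_I\in\Lambda).$$
Accuracy will force $\psi$ to be close to $1$. We first show that truthfulness forces it to have a rigid form.

**Lemma 6.** There are numbers $\varphi(\omega)\ge0$ such that, for $|x|\le\varepsilon$,
$$\psi(x)=\cosh(\beta x)\,f(x),\qquad f(x)=\sum_{\omega\in\{\pm1\}^m}\varphi(\omega)\prod_{t=1}^m(1+4x\omega_t).$$

*Proof.* Condition on all the types, and suppose that $q_i=q\in\Lambda$. Then $a_i\le3/4$, so each $U_{it}$ has mean $q$. Let $U^{i,q}$ be $U$ with row $i$ replaced by fresh independent Bernoulli($q$) bits. By Lemma 2, this replacement does not change the conditional expectation of $W_i$.

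Define $H_i(q,\omega)=\mathbb E[W_i(U^{i,q})\mid\omega]$, where we also average over the types of the other forecasters. This quantity is nonnegative. It does not depend on $x$, because $x$ affects $U^{i,q}$ only through the law of $\omega$.

On $\Lambda$, the density of $q_i$ is
$$\tfrac12\big(\rho(q-x)+\rho(q+x)\big)=\rho(q)\cosh(\beta x).$$
Also $\Pr_x(\omega)=2^{-m}\prod_t(1+4x\omega_t)$. Summing $\Pr_x(I=i,\ q_i\in\Lambda)$ over $i$ proves the lemma, with
$$\varphi(\omega)=2^{-m}\sum_i\int_\Lambda\rho(q)H_i(q,\omega)\,dq .\qquad∎$$

**Lemma 7.**
$$\text{(a)}\ \ \psi(0)\le\tfrac1{10}\,e^{144m/\beta^2},\qquad\qquad\text{(b)}\ \ \max_{|x|\le\varepsilon}\big(1-\psi(x)\big)\ge\tfrac18\,e^{-948m/\beta^2}.$$

*Proof.* (a) Take $x=3/\beta$, so that $16x^2\le1/4$. Apply the arithmetic–geometric mean inequality to each $\omega$ separately. Since $\psi\le1$, this gives
$$\frac1{\cosh3}\ge\frac{f(x)+f(-x)}2\ge(1-16x^2)^{m/2}f(0)\ge e^{-16mx^2}\psi(0).$$
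Now use $\cosh3>10$.

(b) The formula in Lemma 6 extends $\psi$ to an entire function. Put $h=\pi/(2\beta)\le\varepsilon$, and let $\Sigma$ be the square $\{x+\mathrm iv:|x|\le h,\ 0\le v\le2h\}$.

On $\Sigma$ we have $1+4x\omega_t\ge1/2$, and hence
$$|1+4(x+\mathrm iv)\omega_t|\le(1+4x\omega_t)\,e^{32v^2}.$$
Since $\varphi\ge0$ and $|\cosh\beta(x+\mathrm iv)|\le\cosh\beta x$, it follows that
$$|\psi(x+\mathrm iv)|\le\psi(x)e^{32mv^2}\le e^{316m/\beta^2}.$$

Let $E=1-\psi$, and let $\Delta$ be the maximum in (b). Then $|E|\le2e^{316m/\beta^2}$ on $\Sigma$, and $|E|\le\Delta$ on the bottom side of $\Sigma$. At the center $c=\mathrm ih$ we have $\cosh(\beta c)=0$, so $E(c)=1$.

Consider the entire function
$$z\mapsto\prod_{k=0}^3E\big(c+\mathrm i^k(z-c)\big).$$
It equals $1$ at $c$. For $z\in\partial\Sigma$, one of its four arguments lies on the bottom side. The maximum principle gives $1\le\Delta\,(2e^{316m/\beta^2})^3$. ∎

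**Lemma 8.** If $M$ is also $(\varepsilon,\delta)$-accurate, then for $|x|\le\varepsilon$,
$$1-\psi(x)\le\delta+2/n+4e^{-2m\varepsilon^2}.$$

*Proof.* Let $\bar U_j=\frac1m\sum_tU_{jt}$. For fixed $U$ and $y$, apply the accuracy guarantee to the reports $R(U,y)$ with $\theta=y$. Forecaster $j$ then has accuracy $3/4+\bar U_j/4$. Hence
$$\Pr\big(\bar U_I<\max_j\bar U_j-4\varepsilon\big)\le\delta .$$

Write $\bar U_j=\Gamma(a_j,g_j)$, where $\Gamma(a,g)=\frac1m\sum_t\mathbf 1\{V_t\le a+g\omega_t/4\}$. This function is nondecreasing in $a$, and its mean is $a+gx$ for $a\in[1/4,3/4]$. By Hoeffding's inequality, except with probability $4e^{-2m\varepsilon^2}$, both signs $g$ satisfy
$$\Gamma(\tfrac14+2\varepsilon,g)\le\tfrac14+4\varepsilon,\qquad \Gamma(\tfrac14+12\varepsilon,g)\ge\tfrac14+10\varepsilon .$$

Suppose that these inequalities and $\mathcal G$ hold, and that $q_I\notin\Lambda$. Since $q_I\le1/2+\varepsilon<2/3$, we must have $q_I<1/4+\varepsilon$. So $a_I<1/4+2\varepsilon$, and therefore $\bar U_I\le\max_j\bar U_j-6\varepsilon$. This has probability at most $\delta$. Together with (5), this proves the lemma. ∎

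### 5.2 Proof of Theorem 1(b)

Assume $\log n\ge10^5$, and let $M$ be truthful and $(\varepsilon,\delta)$-accurate.

**Step 1: $m\ge\log_2n\ge10^5$.** Suppose that $2^m<n$. Let $2^m$ forecasters report the distinct vectors in $\{0,1\}^m$, and let the rest report $1/2$ on every event. For each $y$, accuracy at $\theta=y$ says that the second group wins with probability at most $1/3$ on outcome $y$. Accuracy at $\theta=(\frac12,\dots,\frac12)$ says that it wins with probability at least $2/3$ on average over $y$. This is a contradiction.

**Step 2: $m\varepsilon^2\ge10^{-5}\log^2n$.** Put $\varepsilon'=\max(\varepsilon,\sqrt{2/m})$. By Step 1, $\varepsilon'\le1/200$. The mechanism is $(\varepsilon',\delta)$-accurate, so we may apply Section 5.1 with $\varepsilon'$ in place of $\varepsilon$. Lemma 8 gives
$$1-\psi(0)\le1/3+2/n+4e^{-4}<1/2 .$$
Since $m/\beta^2=576\,m\varepsilon'^2/\log^2n$, Lemma 7(a) gives
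$$m\varepsilon'^2\ge\frac{\log5}{144\cdot576}\log^2n\ge10^{-5}\log^2n\ge\log n>2 .$$
In particular $\varepsilon'\ne\sqrt{2/m}$, so $\varepsilon'=\varepsilon$.

**Step 3: the dependence on $\delta$.** Let $u=m\varepsilon^2/\log^2n$, so that $u\ge10^{-5}$. Step 2 gives $4e^{-2m\varepsilon^2}\le1/n$. By Lemma 8,
$$1-\psi(x)\le\delta+3/n\le4\delta\qquad(|x|\le\varepsilon).$$
Lemma 7(b) now yields
$$\log(1/\delta)\le\log32+948\cdot576\,u\le10^6u .\qquad∎$$

### 5.3 Proof of Theorem 2(b)

Let $(w_t)$ be a truthful online mechanism. If it uses internal randomness, let $w_t$ denote its marginal selection probabilities. Then $M=\frac1T\sum_tw_t$ is a truthful mechanism on $m=T$ events.

Use Section 5.1 with $x=0$ and $\varepsilon=\log n/(288\sqrt T)$. Then $\varepsilon\le1/200$ and $\beta=12\sqrt T$. Lemma 7(a) gives $\psi(0)\le e/10$. By (5), the event $\mathcal G\cap\{q_I\notin\Lambda\}$ has probability at least $1/2$.

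Let $p_j=\Pr(U_{jt}=1\mid\text{types})$. On this event, $p_I<1/4+\varepsilon$ and $\max_jp_j\ge1/4+12\varepsilon$. Therefore
$$\mathbb E\big[\max_jp_j-p_I\big]\ge11\varepsilon/2 .$$

Given the types, the rounds are independent, and $s_{jt}$ has mean $3/4+p_j/4$. Since $w_t$ depends only on earlier rounds,
$$\mathbb E\sum_t\langle w_t,s_t\rangle=T\big(\tfrac34+\tfrac14\mathbb Ep_I\big),\qquad\mathbb E\max_j\sum_ts_{jt}\ge T\big(\tfrac34+\tfrac14\mathbb E\max_jp_j\big).$$
The expected regret is thus at least $11\varepsilon T/8\ge\sqrt T\log n/288$. Some fixed sequence has regret at least this large. ∎

## 6. What remains open

The online bounds differ by a factor $\sqrt{\log T}$. In particular, they do not determine the dependence on $n$ when $n$ is fixed and $T\to\infty$.

Frongillo et al. [F] use a weaker notion of truthfulness, in which each forecaster treats her rivals' reports as constants. Our upper bounds hold for that notion too, and improve its best known bound from $O(\varepsilon^{-2}n\log n)$ to $O(\varepsilon^{-2}\log^2n)$ for constant $\delta$. Lemma 2, however, uses beliefs in which rivals' reports are correlated with outcomes, as allowed in [W] and [K]. For the weaker notion a gap of one factor $\log n$ remains.
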